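\documentclass[leqno,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools}
\usepackage[colorlinks,hypertexnames=false]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\del}{\partial}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\Abs}{\|}{\|}
\DeclarePairedDelimiter{\set}{\lbrace}{\rbrace}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\qandq}{\quad\text{and}\quad}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
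\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Singularities of stationary Yang--Mills connections\\ in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that a stationary admissible Yang--Mills connection over a Riemannian $5$--manifold has at most countably many singular points.
  This is the five-dimensional case of a conjecture of Tian.
  We also prove that, away from a closed countable set, every Uhlenbeck limit in dimension five consists of a smooth connection and disjoint geodesics with constant multiplicities.
\end{abstract}

{\small\noindent\textbf{MSC2020:} 53C07; 58E15, 35B65}

\section{Introduction}

A unitary connection $A$ on a Hermitian vector bundle over a Riemannian $n$--manifold $(X,g)$ is Yang--Mills if $\rd_A^*\rF_A=0$.
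For $n\geq5$ such connections can develop singularities which cannot be removed.
Following Tian \cite{Tian}, one therefore studies \emph{admissible} Yang--Mills connections.
These are defined on a bundle over the complement of a closed set of locally finite $\sH^{n-4}$--measure and have $\rF_A\in L^2_{\rm loc}(X)$.
We write $\sing(A)$ for the set of points across which the bundle and the connection do not extend smoothly.
An admissible Yang--Mills connection is \emph{stationary} if
\begin{equation}
  \label{Eq_Stationary}
  \int_X \abs{\rF_A}^2\Div v-2\sum_{a=1}^n\inner{\iota_{\nabla_{e_a}v}\rF_A}{\iota_{e_a}\rF_A}=0
\end{equation}
for every compactly supported vector field $v$.
Here $(e_a)$ is an orthonormal frame and $\abs{\rF_A}^2=\sum_{a<b}\abs{\rF_A(e_a,e_b)}^2$.
In this case Price's monotonicity formula \cite{Price} shows that the measure $\mu=\abs{\rF_A}^2\vol$ has a density
\begin{equation}
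  \label{Eq_Density}
  \Theta(p):=\lim_{r\to0}r^{4-n}\mu(B_r(p))
\end{equation}
at every point.
Tao and Tian \cite{TaoTian} proved that $\sing(A)=\set{\Theta>0}$, and therefore $\sH^{n-4}(\sing(A))=0$.
Tian \cite[Section 5.3]{Tian} conjectured that $\sing(A)$ has Hausdorff dimension at most $n-5$.

For Hermitian Yang--Mills connections over K\"ahler manifolds much more is known.
The singular set is that of a reflexive sheaf, by the work of Bando and Siu \cite{BandoSiu}.
Jacob, S\'a Earp, and Walpuski \cite{JSW} determined the tangent cones at a class of isolated singularities, and Chen and Sun \cite{ChenSun1,ChenSun2} did so at all singularities.
Without a holomorphic structure there is a theory of tangent cones at isolated singularities \cite{Yang,CaniatoParise}, but even for $n=5$ it has not been known that a singular connection must have an isolated singularity.
The difficulty is bubbling.
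A tangent cone at a singular point can be flat, with all of the energy concentrated in codimension four; \cite{ChenSun1} contains an example with $n=6$.
Dimension reduction gives no information about the set of points at which the energy concentrates on an $(n-4)$--plane.

Our main result proves Tian's conjecture in the first dimension in which singularities occur.

\begin{theorem}
  \label{Thm_Main}
  If $A$ is a stationary admissible Yang--Mills connection over a Riemannian $5$--manifold, then $\sing(A)$ is at most countable.
  Moreover, for every $\Lambda>0$ there is an $\eta>0$, depending only on $\Lambda$ and the rank of the bundle, such that every $p\in\sing(A)$ with $\Theta(p)\leq\Lambda$ has a neighbourhood in which all other singular points $q$ satisfy
  \begin{equation*}
    \Theta(q)\leq\Theta(p)-\eta.
  \end{equation*}
\end{theorem}

In particular, the isolated singularities are dense in $\sing(A)$.
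Over a compact set, discarding the isolated points finitely many times exhausts the singular set.

The proof also describes the boundary of the moduli space.
Let $(A_i)$ be a sequence of smooth, or stationary admissible, Yang--Mills connections of fixed rank and locally bounded energy.
After passing to a subsequence, $\abs{\rF_{A_i}}^2\vol$ converges to a Radon measure $\mu$, the density \eqref{Eq_Density} exists, and $\Sigma:=\set{\Theta>0}$ is closed.
Over $X\setminus\Sigma$ the $A_i$ converge, up to gauge, to a Yang--Mills connection $A$, and $\mu=\abs{\rF_A}^2\vol+\nu$ with $\nu$ supported on $\Sigma$ \cite{Nakajima,Tian,TaoTian}.
We call $(A,\nu)$ an \emph{Uhlenbeck limit}.

\begin{theorem}
  \label{Thm_Limits}
  Let $(A,\nu)$ be an Uhlenbeck limit over a Riemannian $5$--manifold $X$.
  There is a closed, at most countable, set $Z\subset\Sigma$ such that:
  \begin{enumerate}
  \item $A$ extends to a smooth Yang--Mills connection over $X\setminus Z$.
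  \item $\Sigma\setminus Z$ is an embedded $1$--dimensional submanifold of $X\setminus Z$ whose components are geodesics.
  \item On each of these geodesics, $\nu$ is a constant multiple of $\sH^1$.
  \end{enumerate}
  The second assertion of Theorem~\ref{Thm_Main} holds with $Z$ in place of $\sing(A)$.
\end{theorem}

\begin{remark}
  The bound previously available for stationary connections in dimension five is $\sH^1(\sing(A))=0$; see \cite{TaoTian,MeyerRiviere,SmithUhlenbeck} and, for weak connections, \cite{CaniatoRiviere}.
  Petrache and Rivi\`ere \cite{PetracheRiviere} proved that energy minimisers in dimension five have isolated singularities; in their setting there is no bubbling.
  For Uhlenbeck limits, Tian \cite{Tian} proved that $\Sigma$ is rectifiable, and Naber and Valtorta \cite{NaberValtorta} identified the density of $\nu$ almost everywhere.
  We make no assumption on the structure group, the bubbles, or the tangent cones.
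  We do not prove that \emph{every} singularity is isolated, and Tian's conjecture for $n\geq6$ is not settled here.
\end{remark}

The idea of the proof is that a thin tube of curvature cannot pinch off at two places.
Write $\R^5=\R\times\R^4$ with coordinates $(y,x)$.
If a Yang--Mills connection decays fast enough in $x$, then \eqref{Eq_Stationary} implies the virial identity
\begin{equation}
  \label{Eq_FormalVirial}
  \frac{\rd^2}{\rd y^2}\int_{\R^4}\abs{x}^2\left(\abs{\rF_A}^2-2\abs{\iota_{\del_y}\rF_A}^2\right)
  =4\int_{\R^4}\abs{\iota_{\del_y}\rF_A}^2.
\end{equation}
Thus the square of the width $\rho$ of the tube should behave like a convex function of $y$.
To use this locally one has to cut off in $x$, and the resulting error must be $o(\rho^2)$, although $\rho$ can be arbitrarily small compared with the surrounding curvature.
This is just possible, provided the decay estimates around the tube have the optimal exponents.

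Several ingredients have antecedents.
The model for Theorem~\ref{Thm_Limits} is the work of Allard and Almgren \cite{AllardAlmgren} on stationary $1$--varifolds, and we treat the stress-energy tensor as a generalised varifold in the sense of Ambrosio and Soner \cite{AmbrosioSoner}.
The optimal decay on four-dimensional necks is due to R\aa de \cite{Rade}.
Waldron \cite{Waldron} combined such decay with a weighted stress-energy identity to exclude finite-time singularities of the four-dimensional Yang--Mills flow.
The refined Kato inequality is used as in \cite{Rade,SmithUhlenbeck}.

Our arguments also apply to tangent cones in dimension six, that is, to Uhlenbeck limits of rescalings about a point.
The following is proved in Section~\ref{Sec_Links}.

\begin{prop}
  \label{Prop_Links}
  Every tangent cone of a stationary admissible Yang--Mills connection over a Riemannian $6$--manifold is the cone over a pair $(A',\nu')$ on $S^5$ which satisfies the conclusions of Theorem~\ref{Thm_Limits}.
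  In particular, its connection is smooth away from the vertex and countably many rays.
\end{prop}

Two standard examples show that the exceptional sets cannot be dispensed with.

\begin{example}
  Let $A$ be the pullback of the round charge one instanton on $S^4$ to $\R^5\setminus\set{0}$.
  The left-hand side of \eqref{Eq_Stationary} is a distribution supported at $0$.
  By homogeneity it is of the form $\inner{w}{v(0)}$, and by $\mathrm{SO}(5)$--invariance $w=0$.
  Hence, $A$ is stationary and $\sing(A)=\set{0}$.
\end{example}

\begin{example}
  Choose at least two, but finitely many, lines through $0\in\R^5$.
  For each line, pull back a sequence of shrinking instantons from its orthogonal complement, and form the direct sum.
  These are smooth Yang--Mills connections.
  In the limit $A$ is flat, $\Sigma$ is the union of the lines, and $Z$ must contain $0$.
\end{example}

\section{Reduction to a two-point theorem}

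We begin by listing the properties of Uhlenbeck limits which enter the proof.
Fix $\epsilon_0>0$.
Call a geodesic ball \emph{small} if it is a normal coordinate ball on which, after rescaling to unit radius, the metric is $\epsilon_0$--close to the Euclidean metric $g_0$ in $C^6$.

\begin{definition}
  \label{Def_Ideal}
  An \emph{ideal connection} $(A,\mu,Q)$ over $(X^n,g)$ consists of a Yang--Mills connection $A$ over the complement of a closed set $\Sigma$, a Radon measure $\mu$, and a $\mu$--measurable symmetric $2$--tensor $Q$ with $0\leq Q\leq g$ and $\tr Q=2$, subject to the following conditions.
  \begin{enumerate}
  \item[(a)] Over $X\setminus\Sigma$ we have $\mu=\abs{\rF_A}^2\vol$ and $Q(v,w)\mu=\inner{\iota_v\rF_A}{\iota_w\rF_A}\vol$.
  \item[(b)] With $P:=g-2Q$, we have $\int\inner{P}{\nabla v}\,\rd\mu=0$ for every compactly supported $C^1$ vector field $v$.
  \item[(c)] If $B_r(p)$ is small and $r^{4-n}\mu(B_r(p))\leq\epsilon_0$, then $p\notin\Sigma$ and
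    \begin{equation*}
      r^4\abs{\rF_A}^2(p)\leq\epsilon_0^{-1}r^{4-n}\mu(B_r(p)).
    \end{equation*}
  \end{enumerate}
  We set $\nu:=\mu|_\Sigma$.
\end{definition}

The $\epsilon$--regularity theorem \cite{Nakajima,TaoTian,SmithUhlenbeck,ChenWentworth} asserts the following for a suitable $\epsilon_0$, depending only on $n$ and the rank.
If $A$ is stationary and admissible, $B_r(p)$ is small, and $r^{4-n}\int_{B_r(p)}\abs{\rF_A}^2\leq\epsilon_0$, then $A$ extends smoothly over a concentric ball of comparable radius, and the bound in (c) holds on that ball.%
\footnote{%
  In the references the bundle is taken to be trivial over the ball minus the singular set.
  This is no restriction.
  In \cite{SmithUhlenbeck} the curvature bound is deduced from a scalar differential inequality, which does not involve a trivialisation.
  Once the curvature is bounded, a radially parallel frame has bounded covariant derivative away from a closed set of codimension three, and so it extends to a locally Lipschitz trivialisation.}
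Consequently, a stationary admissible Yang--Mills connection defines an ideal connection with $\Sigma=\sing(A)$ and $\nu=0$.
After decreasing $\epsilon_0$, every Uhlenbeck limit also defines an ideal connection: take $Q\mu$ to be a weak limit of the tensors $\inner{\iota_\cdot\rF_{A_i}}{\iota_\cdot\rF_{A_i}}\vol$.

Let $R$ denote the distance from a point $p$.
Inserting radial vector fields into (b), and using $\tr P=n-4$, gives the usual monotonicity formula: if $B_r(p)$ is small, its Riemann curvature is bounded by $\kappa$, and $0<s<r$, then
\begin{equation}
  \label{Eq_Monotonicity}
  e^{c\kappa r^2}\frac{\mu(B_r(p))}{r^{n-4}}-e^{c\kappa s^2}\frac{\mu(B_s(p))}{s^{n-4}}
  \geq2\int_{B_r(p)\setminus B_s(p)}R^{4-n}Q(\del_R,\del_R)\,\rd\mu.
\end{equation}
Thus $\Theta$ is defined.
It vanishes off $\Sigma$, and by (c) it is at least $\epsilon_0$ on $\Sigma$.

From now on $n=5$, except in Section~\ref{Sec_Links}.
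In particular, $\tr P=1$.

\begin{prop}
  \label{Prop_Cones}
  Let $\mu$ be a Radon measure on $\R^5$, let $0\leq Q\leq g_0$ and $\tr Q=2$, and suppose that (b) holds.
  If $Q(z,z)=0$ for $\mu$--almost every $z$, then in polar coordinates $\mu=\rd R\otimes\sigma$ for a measure $\sigma$ on $S^4$ with
  \begin{equation}
    \label{Eq_Balanced}
    \int_{S^4}\omega\,\rd\sigma(\omega)=0.
  \end{equation}
  If, in addition, $Q(z-q,z-q)=0$ almost everywhere for some $q\neq0$, then $Q(q,\cdot)=0$ almost everywhere and $\mu$ is a constant multiple of $\sH^1|_{\R q}$.
\end{prop}

\begin{proof}
  Since $Q\geq0$, we have $Q(z,\cdot)=0$.
  Inserting $v=\phi(z)z$ into (b) gives $\int(z\cdot\nabla\phi+\phi)\,\rd\mu=0$ for all test functions $\phi$.
  This says that $\mu$ is homogeneous of degree one.
  Inserting $v=\phi(R)w$, with $w$ constant and $\phi=1$ near $0$, gives \eqref{Eq_Balanced}.
  In the second case, subtracting the identities for the two centres shows that $Q(q,\cdot)=0$ and $\int q\cdot\nabla\phi\,\rd\mu=0$.
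  Hence, $\mu$ is the product of Lebesgue measure on $\R q$ with a dilation invariant Radon measure on $q^\perp$.
  The latter must be a multiple of the Dirac measure at $0$.
\end{proof}

Call $p\in\Sigma$ \emph{regular} if it has a neighbourhood in which $\Sigma$ is a geodesic passing through $p$, $A$ extends smoothly, and $\nu$ is a constant multiple of $\sH^1|_\Sigma$.
This multiple is $\Theta(p)/2\geq\epsilon_0/2$.

\begin{theorem}
  \label{Thm_TwoPoints}
  For every $\Lambda>0$ there is an $\eta>0$, depending only on $\Lambda$, $\epsilon_0$, and the rank, with the following property.
  Let $g$ be a smooth metric on $\bar B_1\subset\R^5$ with $\Abs{g-g_0}_{C^{10}}\leq\eta$, and let $(A,\mu,Q)$ be an ideal connection over $(B_1,g)$ with $\mu(B_1)\leq\Lambda$.
  If $p,q\in\Sigma\cap B_\eta$ are distinct and
  \begin{equation*}
    \min\set{\Theta(p),\Theta(q)}\geq\mu(B_1)-\eta,
  \end{equation*}
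  then every interior point of the geodesic segment from $p$ to $q$ is a regular point of $\Sigma$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{Thm_Main} and~\ref{Thm_Limits}, assuming Theorem~\ref{Thm_TwoPoints}]
  We prove the conclusions of Theorem~\ref{Thm_Limits} for every ideal connection.
  Let $Z$ be the set of points of $\Sigma$ which are not regular.
  It is closed, and the three numbered assertions hold by definition.

  Let $\eta\leq1$ be the constant which Theorem~\ref{Thm_TwoPoints} provides for $\Lambda+1$.
  Let $p\in Z$ with $\Theta(p)\leq\Lambda$, and suppose that distinct points $q_k\in Z$ with $\Theta(q_k)\geq\Theta(p)-\eta/2$ converge to $p$.
  After rescaling a sufficiently small ball about $p$ to unit radius, we have $\Abs{g-g_0}_{C^{10}}\leq\eta$ and $\mu(B_1)\leq\Theta(p)+\eta/2$.
  For large $k$ the open segment from $p$ to $q_k$ therefore consists of regular points.
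  Each direction in which such a segment leaves $p$ contributes at least $\epsilon_0/2$ to $\Theta(p)$, so only finitely many directions occur.
  But then some $q_k$ lies in the interior of the segment from $p$ to some $q_l$, and is regular.
  This contradiction proves that the density drops by $\eta/2$.

  On a relatively compact open set, $\Theta$ is bounded by some $\Lambda$.
  There each of the sets $\set{p\in Z:k\eta/2\leq\Theta(p)<(k+1)\eta/2}$ is discrete; hence, $Z$ is countable.
  Finally, if $\nu=0$, then there are no regular points and $Z=\Sigma$.
  This gives Theorem~\ref{Thm_Main}.
\end{proof}

The proof of Theorem~\ref{Thm_TwoPoints} occupies the next four sections.

\paragraph{Conventions and notation.}

The letter $c$ stands for a positive constant which depends only on $\Lambda$, $\epsilon_0$, and the rank, and which may vary from line to line.
Both $a\lesssim b$ and $a=O(b)$ refer to such a constant.
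We use the sign convention $\Delta=\rd^*\rd$.
Rescaling by $t$ means replacing $g$ by $t^{-2}g$ and $\mu$ by $t^{-1}\mu$, and dilating coordinates accordingly.

Points of $\R\times\R^4$ are written $z=(y,x)$.
We set $r:=\abs{x}$, call $\set{r=0}$ the axis, and define
\begin{equation*}
  C:=\set{\abs{y}\leq2,\ r\leq1}.
\end{equation*}
In Sections~\ref{Sec_Pointwise}--\ref{Sec_Convexity} we consider ideal connections over a neighbourhood of $C$.
We assume that the axis is a unit speed geodesic and that $(y,x)$ are Fermi coordinates along it, and we set $\kappa:=\Abs{g-g_0}_{C^6(C)}$.
Then $g=\rd r^2+g_r$, with $g_r$ a metric on the level sets of $r$; moreover, $g-g_0=O(\kappa r^2)$ and $\del g=O(\kappa r)$.
Set $Q_{yy}:=Q(\del_y,\del_y)$.
The matrix $(P^a_b)$ of $P$ has trace one and is symmetric up to $O(\kappa r^2)$.
With $j$ referring to an $x$--direction,
\begin{equation}
  \label{Eq_PInCoordinates}
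  \begin{gathered}
    \inner{P}{\nabla v}=P^a_b\,\del_av^b+O(\kappa r\abs{v}),\\
    P^y_y=1-2Q_{yy}+O(\kappa r^2),\qandq
    \abs{P^j_y}\lesssim Q_{yy}^{1/2}+\kappa r^2.
  \end{gathered}
\end{equation}
Finally, we fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\section{A priori pointwise estimate}
\label{Sec_Pointwise}

For a constant $\delta_0\in(0,1)$, which is fixed by the next proposition, set
\begin{equation*}
  \sB:=\Sigma\cup\set{z\notin\Sigma:r^2\abs{\rF_A}>\delta_0}.
\end{equation*}
We say that an ideal connection is \emph{$\rho$--thin} if $\kappa\leq\delta_0$ and $\sB\cap C\subset\set{r<\rho}$.

\begin{prop}
  \label{Prop_Pointwise}
  If $\delta_0$ is sufficiently small, then every $\rho$--thin ideal connection satisfies
  \begin{equation*}
    r^2\abs{\rF_A}\lesssim(\rho/r)^{1/2}+r^{3/2}
    \quad\text{for }\abs{y}\leq3/2\text{ and }\rho\leq r\leq1.
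  \end{equation*}
\end{prop}

\begin{proof}
  Since $\rF_A$ is closed and coclosed, it satisfies the refined Kato inequality $\abs{\nabla_A\rF_A}^2\geq\frac54\abs{\rd\abs{\rF_A}}^2$; see \cite[Section 3]{SmithUhlenbeck}.
  Together with the Weitzenb\"ock formula this gives
  \begin{equation}
    \label{Eq_Bochner}
    \tfrac12\Delta\abs{\rF_A}^2+\tfrac54\abs{\rd\abs{\rF_A}}^2\lesssim(\abs{\rF_A}+\kappa)\abs{\rF_A}^2.
  \end{equation}
  Hence, on $C\cap\set{r\geq\rho}$ the function $u:=\abs{\rF_A}^{3/4}$ satisfies $u\leq r^{-3/2}$ and, wherever it is positive, $\Delta u\leq c\delta_0r^{-2}u$.

  Let $R_\pm$ be the Euclidean distance from $(\pm2,0)$.
  For the Euclidean Laplacian,
  \begin{equation*}
    \Delta_0(r^{-a}R_\pm^{-b})=\left(\frac{a(2-a)}{r^2}+\frac{b(3-2a-b)}{R_\pm^2}\right)r^{-a}R_\pm^{-b}.
  \end{equation*}
  Therefore,
  \begin{equation*}
    w:=\rho^{3/8}r^{-15/8}+r^{-3/8}\bigl(R_+^{-9/8}+R_-^{-9/8}\bigr)
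  \end{equation*}
  satisfies $\Delta_0w\geq\frac{15}{64}r^{-2}w$.
  Since $(\Delta-\Delta_0)w=O(\kappa w)$, for small $\delta_0$ we have $\Delta w\geq\frac15r^{-2}w$ and $c\delta_0<\frac15$.
  It follows that $u/w$ has no positive maximum in the interior of $C\cap\set{r\geq\rho}$.
  On the boundary of this region $r^{-3/2}\lesssim w$.
  Consequently, $u\lesssim w$ throughout.
  For $\abs{y}\leq3/2$ we have $R_\pm\geq1/2$, and the assertion follows.
\end{proof}

\section{A priori neck estimates}
\label{Sec_Neck}

The exponents in Proposition~\ref{Prop_Pointwise} are too weak for localising \eqref{Eq_FormalVirial}.
We need the exponent $2$ at both ends of the neck, and we obtain it after averaging in $y$.
Throughout this section the ideal connection is $\rho$--thin.
Set
\begin{equation*}
  \zeta(y):=(1-y^2)_+^{14},\qquad
  \delta(r):=(\rho/r)^{1/2}+r,\qquad
  \epsilon:=\rho+\sup_{C\cap\set{r\geq\rho}}r^3\abs{\rF_A},
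\end{equation*}
and define
\begin{equation*}
  f(r)^2:=r^4\int_{\R\times S^3}\zeta(y)\abs{\rF_A}^2(y,r\omega)\,\rd y\,\rd\omega
  \qandq
  D(t):=\int_{\set{r\leq t}}\zeta\,Q_{yy}\,\rd\mu.
\end{equation*}
For every $h>0$ we have
\begin{equation}
  \label{Eq_Weight}
  (1-y^2)_+^{12}\leq h^{-1}\zeta+h^6.
\end{equation}
There is a constant $c_1\geq4$ for which the following two estimates hold.

\begin{prop}
  \label{Prop_Outer}
  For $c_1\rho\leq s\leq r\leq1/c_1$ we have
  \begin{equation*}
    f(r)^2\lesssim\frac{s}{r}f(s)^2+\epsilon^2r^4.
  \end{equation*}
\end{prop}

\begin{prop}
  \label{Prop_Inner}
  For $c_1\rho\leq r\leq t\leq1/c_1$ we have
  \begin{equation*}
    f(r)^2\lesssim(\rho/r)^4+f(t)^2+D(2t)+\rho t^3+t^6.
  \end{equation*}
\end{prop}

Both come from differential inequalities in $\tau:=\log r$.
Dots denote derivatives with respect to $\tau$.
No exponent is lost in integrating these inequalities, because $\delta$ is integrable in $\tau$.

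\begin{prop}
  \label{Prop_ODE}
  Given $c>0$, the following holds for all sufficiently large $c_1$.
  Let $\lambda\in\set{1,2}$ and $[\tau_0,\tau_1]\subset[\log(c_1\rho),-\log c_1]$.
  Let $u,J\geq0$ be continuous on $[\tau_0,\tau_1]$.
  If, wherever $u>0$, the function $u$ is $C^2$ and $\ddot u\geq(\lambda^2-c\delta)u-J$, then $u\leq2u_0$ with
  \begin{equation*}
    u_0(\tau):=e^{-\lambda(\tau-\tau_0)}u(\tau_0)+e^{-\lambda(\tau_1-\tau)}u(\tau_1)
    +\frac1{2\lambda}\int_{\tau_0}^{\tau_1}e^{-\lambda\abs{\tau-\tau'}}J(\tau')\,\rd\tau'.
  \end{equation*}
\end{prop}

\begin{proof}
  By adding a small constant to $J$, we can assume that $u_0>0$.
  The maximum principle for $\del_\tau^2-\lambda^2$ gives
  \begin{equation*}
    u(\tau)\leq u_0(\tau)+\frac{c}{2\lambda}\int_{\tau_0}^{\tau_1}e^{-\lambda\abs{\tau-\tau'}}\delta(e^{\tau'})u(\tau')\,\rd\tau'.
  \end{equation*}
  By the triangle inequality, $e^{-\lambda\abs{\tau-\tau'}}u_0(\tau')\leq u_0(\tau)$.
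  Moreover, $\int\delta\,\rd\tau'\leq3c_1^{-1/2}$.
  Hence, for large $c_1$, the number $m:=\max u/u_0$ satisfies $m\leq1+m/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Outer}]
  Set $w:=\abs{\rF_A}$ and $G(r):=r^{-4}f(r)^2+\epsilon^2$.
  We have
  \begin{equation*}
    -\Delta=\del_r^2+\bigl(3/r+O(\kappa r)\bigr)\del_r-\Delta_{g_r}.
  \end{equation*}
  Integrate \eqref{Eq_Bochner} over a level set of $r$ against $\zeta\,\rd y\,\rd\omega$, and integrate the tangential Laplacian by parts.
  The ratio of $r^3\rd y\,\rd\omega$ to the volume form of $g_r$ has bounded logarithmic derivative.
  Since $w\lesssim\delta r^{-2}$ by Proposition~\ref{Prop_Pointwise}, we obtain
  \begin{align*}
    \frac12\left(G''+\frac3rG'\right)
    &\geq\frac54\int\zeta\abs{\rd w}^2-c\int(\zeta+\abs{\zeta'})w\abs{\rd w}-c\delta r^{-2}G\\
    &\geq\frac65\int\zeta\abs{\del_rw}^2-c\int(1-y^2)_+^{12}w^2-c\delta r^{-2}G.
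  \end{align*}
  By \eqref{Eq_Weight} with $h=r$, and because $r^6w^2\leq\epsilon^2$, the second integral in the last line is $O(r^{-1}G)=O(\delta r^{-2}G)$.
  By the Cauchy--Schwarz inequality, $(G')^2\leq4G\int\zeta\abs{\del_rw}^2$.
  Therefore,
  \begin{equation*}
    G''+\frac3rG'-\frac35\frac{(G')^2}{G}\geq-c\delta r^{-2}G.
  \end{equation*}
  In terms of $u:=rG^{2/5}$ this reads $\ddot u\geq(1-c\delta)u$.
  Proposition~\ref{Prop_ODE} on $[\log s,-\log c_1]$ yields
  \begin{equation*}
    G(r)\lesssim(s/r)^5G(s)+G(1/c_1).
  \end{equation*}
  Since $G(1/c_1)\lesssim\epsilon^2$, multiplying by $r^4$ proves the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Inner}]
  Set $E:=\iota_{\del_y}\rF_A$.
  Denote by $\rF^\perp$ the restriction of $\rF_A$ to the slices $\set{y}\times\R^4$.
  Set $j:=\rd_A^*\rF^\perp$, computed on the slices with their Euclidean metric.
  Define
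  \begin{equation*}
    J(r)^2:=r^4\int_{\R\times S^3}\zeta(y)\left(\abs{E}+r\abs{j}+r^2\abs{\nabla_Aj}\right)^2(y,r\omega)\,\rd y\,\rd\omega.
  \end{equation*}

  \setcounter{step}{0}
  \begin{step}
    For $c_1\rho\leq r\leq t$ we have $J(r)^2\lesssim D(2t)+\rho t^3+t^6$.
  \end{step}

  Let $z=(y,x)$ with $\abs{y}\leq1$ and $\abs{x}=r$.
  On $B_{r/4}(z)$ we have $r^2\abs{\rF_A}\lesssim\delta\lesssim1$.
  By the standard interior estimates for Yang--Mills connections with bounded curvature, on $B_{r/8}(z)$ we have
  \begin{equation*}
    \sum_{k=0}^2r^{2k}\abs{\nabla_A^k\rF_A}^2\lesssim r^{-5}\int_{B_{r/4}(z)}\abs{\rF_A}^2.
  \end{equation*}
  The quadratic term in the Weitzenb\"ock formula for $\rF_{ab}$ is a multiple of $\sum_k[\rF_{ak},\rF_{kb}]$.
  Its contraction with $\del_y$ contains a factor $E$.
  Therefore, schematically,
  \begin{equation*}
    \nabla_A^*\nabla_AE=\rF_A*E+\nabla\del_y*\nabla_A\rF_A+(\nabla^2\del_y+\mathrm{Rm})*\rF_A.
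  \end{equation*}
  Here $\nabla\del_y=O(r)$, and the higher derivatives of $\del_y$ which occur are bounded.
  Interior estimates for this linear equation give
  \begin{equation*}
    \sum_{k=0}^2r^{2k}\abs{\nabla_A^kE}^2(z)\lesssim r^{-5}\int_{B_{r/4}(z)}\abs{E}^2+r^4\abs{\rF_A}^2.
  \end{equation*}
  The Yang--Mills equation expresses $j$ as $\pm\nabla_{A,\del_y}E$ plus terms of the form $(g^{-1}-g_0^{-1})*\nabla_A\rF_A$ and $\del g*\rF_A$.
  Hence, $r^2\abs{j}^2+r^4\abs{\nabla_Aj}^2$ obeys the same bound at $z$.
  Now integrate over $z$, using $\zeta(y)\lesssim\zeta(y')+r^{14}$ for $\abs{y-y'}\leq r$.
  The result is
  \begin{equation*}
    J(r)^2\lesssim\int_{\set{r/2\leq\abs{x}\leq2r}}\zeta\abs{E}^2+r^4\delta(r)^2\lesssim D(2t)+\rho t^3+t^6.
  \end{equation*}

  \begin{step}
    Define $b(r)$ like $f(r)$, with the Euclidean norm of $\rF^\perp$ in place of $\abs{\rF_A}$.
    Wherever $b>0$, we have $\ddot b\geq(4-c\delta)b-cJ$.
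  \end{step}

  Identify a punctured slice conformally with a piece of the cylinder $\R\times S^3$.
  In temporal gauge the restriction of $A$ is a path $a(\tau)$ of connections over $S^3$, with $\abs{\dot a}+\abs{\rF_a}\lesssim\delta$.
  Set
  \begin{equation*}
    \beta_\pm:=\dot a\pm*\rF_a,
    \quad\text{so that}\quad
    \abs{\beta_+}^2+\abs{\beta_-}^2=2r^4\abs{\rF^\perp}^2.
  \end{equation*}
  Let $\hat\jmath$ be the part of $r^2j$ tangent to $S^3$.
  Then $\ddot a=\rd_a^*\rF_a-\hat\jmath$ and $\abs{\rd_a^*\dot a}\leq r^3\abs{j}$.
  Together with the Bianchi identity this gives
  \begin{equation*}
    \dot\beta_\pm=\pm*\rd_a\beta_\pm-\hat\jmath
    \qandq
    \abs{\rd_a^*\beta_\pm}\leq r^3\abs{j}.
  \end{equation*}
  Differentiating once more, we obtain
  \begin{equation}
    \label{Eq_BetaDDot}
    \ddot\beta_\pm=(*\rd_a)^2\beta_\pm+O\bigl(\delta\abs{\beta_\pm}+r^3\abs{j}+r^4\abs{\nabla_Aj}\bigr).
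  \end{equation}

  The first eigenvalue of the Hodge Laplacian of $S^3$ is $4$ on coexact $1$--forms and $3$ on exact $1$--forms.
  Hence, every $1$--form $\beta$ satisfies $2\Abs{\beta}\leq\Abs{\rd\beta}+2\Abs{\rd^*\beta}$ in $L^2(S^3)$.
  If $c_1$ is large, then $\delta$ is small.
  In that case, on each sphere, patching the radial gauges centred at two antipodal points produces a gauge in which $\abs{a}\lesssim\delta$.
  Therefore,
  \begin{equation*}
    \Abs{\rd_a\beta}\geq(2-c\delta)\Abs{\beta}-2\Abs{\rd_a^*\beta}.
  \end{equation*}
  Since $\Abs{\rd_a\beta}^2\geq4\Abs{\beta}\Abs{\rd_a\beta}-4\Abs{\beta}^2$, it follows that
  \begin{equation}
    \label{Eq_Spectral}
    \Abs{\rd_a\beta}^2\geq(4-c\delta)\Abs{\beta}^2-8\Abs{\beta}\Abs{\rd_a^*\beta}.
  \end{equation}
  The function $b$ is the norm of $\beta:=(\beta_+,\beta_-)/\sqrt2$ in $L^2(\zeta\,\rd y\,\rd\omega)$.
  By \eqref{Eq_BetaDDot}, \eqref{Eq_Spectral}, and the Cauchy--Schwarz inequality,
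  \begin{equation*}
    b\,\ddot b\geq\inner{\beta}{\ddot\beta}\geq(4-c\delta)b^2-cJb.
  \end{equation*}

  \begin{step}
    We prove the asserted inequality.
  \end{step}

  Apply Proposition~\ref{Prop_ODE} with $\lambda=2$ on $[\log(c_1\rho),\log t]$.
  Since $b(c_1\rho)\lesssim1$ and $b(t)\lesssim f(t)$, this gives $b(r)\lesssim(\rho/r)^2+f(t)+\sup_{[c_1\rho,t]}J$.
  Now use $f\lesssim b+J$ and Step 1.
\end{proof}

\section{Convexity of the second moment}
\label{Sec_Convexity}

The following is the rigorous form of \eqref{Eq_FormalVirial}.
It requires no information on the bubbles inside the tube.

\begin{prop}
  \label{Prop_Convexity}
  Let $(A_i,\mu_i,Q_i)$ be $\rho_i$--thin ideal connections with $\rho_i\to0$ and $\kappa_i\to0$.
  Suppose that $\mu_i(C\cap B_t(z))\lesssim t$ for all balls $B_t(z)$, and that $\rF_{A_i}\to0$ uniformly on compact subsets of $C\setminus\set{r=0}$.
  Suppose that the pushforwards of $\mu_i|_C$ by $(y,x)\mapsto(y,x/\rho_i)$ converge to a Radon measure $\tilde\mu$ on $(-2,2)\times\R^4$.
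  Then there is a convex function $V\colon(-1,1)\to[0,\infty)$ with $V(0)\lesssim1$ such that
  \begin{equation*}
    \int\phi(y)\abs{x}^2\,\rd\tilde\mu=\int\phi V\,\rd y
    \quad\text{for all }\phi\in C^0_c(-1,1).
  \end{equation*}
  If there are points $z_i=(y_i,x_i)\in\sB_i\cap C$ with $y_i\to0$ and $\abs{x_i}\geq\rho_i/4$, then $V(0)>0$.
\end{prop}

\begin{proof}
  We drop the index $i$.
  The hypotheses imply that $\epsilon\to0$, because $r^3\abs{\rF_A}\leq\delta_0r$ for $r\geq\rho$.
  Fix a large number $K$ and set
  \begin{equation*}
    s:=\rho^{1/2},\qquad t:=Ks,\qquad D:=D(2t),\qquad\chi_t:=\chi(r/2t).
  \end{equation*}
  The constants implicit in $\lesssim$ do not depend on $K$.
  The symbol $o(\cdot)$ refers to the limit $i\to\infty$ with $K$ fixed, and $i$ is assumed to be large, depending on $K$.

  \setcounter{step}{0}
  \begin{step}
    We have
    \begin{align}
      \label{Eq_FInside}
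      f(r)^2&\lesssim(\rho/r)^4+\rho^2+D&&\text{for }c_1\rho\leq r\leq4t,\\
      \label{Eq_FCutoff}
      f(r)^2&\lesssim K^{-1}(\rho^2+D)&&\text{for }t\leq r\leq4t.
    \end{align}
  \end{step}

  Propositions~\ref{Prop_Outer} and~\ref{Prop_Inner} give
  \begin{align*}
    f(r)^2&\lesssim K^{-1}f(s)^2+o(\rho^2)&&\text{for }t\leq r\leq4t,\\
    f(r)^2&\lesssim(\rho/r)^4+f(t)^2+D+o(\rho^2)&&\text{for }c_1\rho\leq r\leq t.
  \end{align*}
  Insert the first inequality, with $r=t$, into the second, with $r=s$.
  Since $(\rho/s)^4=\rho^2$, for large $K$ this gives $f(s)^2\lesssim\rho^2+D$.
  Substituting back proves both assertions.

  \begin{step}
    We have $D\lesssim\rho^2$ and $M:=\int\chi_t(1-y^2)_+^{12}r^2\,\rd\mu\lesssim\rho^2$.
  \end{step}

  The region $r\leq c_1\rho$ contributes $O(\rho^2)$ to $M$.
  On the remaining region use \eqref{Eq_Weight} with $h=\rho/r$, and \eqref{Eq_FInside}:
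  \begin{equation}
    \label{Eq_M}
    M\lesssim\rho^2+\int_{c_1\rho}^{4t}r^2\left(\frac r\rho f(r)^2+\frac{\rho^6}{r^6}\right)\frac{\rd r}{r}
    \lesssim\rho^2+K^3\rho^{1/2}(\rho^2+D).
  \end{equation}
  Given $\phi\in C^2(\R)$ supported in $[-1,1]$, insert
  \begin{equation*}
    v:=\chi_t\left(\phi(y)\,r\del_r-\tfrac12\phi'(y)\,r^2\del_y\right)
  \end{equation*}
  into Definition~\ref{Def_Ideal}(b) and use \eqref{Eq_PInCoordinates}.
  The terms involving $\phi'P^y_j$ and $\phi'P^j_y$ cancel up to the error of the metric, and $\sum_jP^j_j=1-P^y_y=2Q_{yy}+O(\kappa r^2)$.
  Therefore,
  \begin{equation}
    \label{Eq_Virial}
    \begin{split}
      \abs*{\int\chi_t\left(4\phi\,Q_{yy}-\phi''r^2P^y_y\right)\rd\mu}
      &\lesssim\kappa\int\chi_t\left(\abs{\phi}+\abs{\phi'}+\abs{\phi''}\right)r^2\,\rd\mu\\
      &\quad+\int_{\set{2t\leq r\leq4t}}\left(\abs{\phi}+r\abs{\phi'}\right)\rd\mu.
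    \end{split}
  \end{equation}
  Take $\phi=\zeta$.
  We have $\zeta+\abs{\zeta'}+\abs{\zeta''}\lesssim(1-y^2)_+^{12}$ and $r\abs{\zeta'}\lesssim\zeta+r^{14}$.
  Using \eqref{Eq_FCutoff} and \eqref{Eq_M}, we obtain
  \begin{equation*}
    D\lesssim M+K^{-1}(\rho^2+D)\lesssim\rho^2+\bigl(K^{-1}+o(1)\bigr)D.
  \end{equation*}
  For large $K$ this gives $D\lesssim\rho^2$, and then \eqref{Eq_M} gives $M\lesssim\rho^2$.

  \begin{step}
    The function $V$ exists, is convex, and satisfies $V(0)\lesssim1$.
  \end{step}

  For $\lambda\geq c_1$, \eqref{Eq_FInside} and Step 2 give
  \begin{equation*}
    \rho^{-2}\int_{\set{r\geq\lambda\rho}}\chi_t\,\zeta\,r^2\,\rd\mu\lesssim\lambda^{-2}+t^2.
  \end{equation*}
  Thus no part of the second moment escapes to infinity.
  Moreover, on $\set{r\leq4t}$ the integral of $\zeta Q_{yy}$ is $O(\rho^2)$, by Step 2 and \eqref{Eq_FCutoff}; hence, $\int\chi_t\zeta r^2Q_{yy}\,\rd\mu=o(\rho^2)$.
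  It follows that for every $\phi\in C_c^\infty(-1,1)$
  \begin{equation*}
    \rho^{-2}\int\chi_t\,\phi''r^2P^y_y\,\rd\mu\longrightarrow\int\phi''\abs{x}^2\,\rd\tilde\mu.
  \end{equation*}
  Now let $\phi\geq0$.
  Since $Q_{yy}\geq0$, it follows from \eqref{Eq_Virial}, \eqref{Eq_FCutoff}, and Step 2 that this limit is at least $-c_\phi K^{-1}$, with $c_\phi$ independent of $K$.
  But the limit does not depend on $K$, so it is non-negative.
  Therefore, the pushforward of $\abs{x}^2\tilde\mu$ to $(-1,1)$ has non-negative second derivative, and is given by a convex function $V$.
  By Step 2, $\int\zeta V\lesssim1$.
  By convexity, $V(0)\leq\int_{-1/2}^{1/2}V\lesssim1$.

  \begin{step}
    If points $z_i$ as in the statement exist, then $V(0)>0$.
  \end{step}

  We have $\rho/4\leq\abs{x_i}<\rho$.
  By Definition~\ref{Def_Ideal}(c) and the definition of $\sB$,
  \begin{equation}
    \label{Eq_Concentration}
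    \mu(B_{\rho/16}(z_i))\geq\rho/c.
  \end{equation}
  We propagate this bound from an interval of length $\rho$ to one of definite length.
  Choose $\psi\in C_c^\infty(\R^4\setminus\set{0};[0,1])$ with $\psi=1$ for $1/8\leq\abs{x}\leq2$.
  Choose $\vartheta\in C_c^\infty(-1,1)$ with $\vartheta\geq0$, $\int\vartheta=1$, and $\vartheta\geq1/2$ on $[-1/2,1/2]$.
  For fixed $h\in(0,1/2)$, let $\phi$ be the compactly supported function with
  \begin{equation*}
    \phi'(y)=\rho^{-1}\vartheta\bigl((y-y_i)/\rho\bigr)-h^{-1}\vartheta(y/h).
  \end{equation*}
  It satisfies $\abs{\phi}\leq1$ and is supported in $[-h,h]$.
  Insert $v=\phi(y)\psi(x/\rho)\del_y$ into Definition~\ref{Def_Ideal}(b).
  The support of $v$ has $\mu$--measure $O(h)$.
  Hence, by \eqref{Eq_PInCoordinates}, the Cauchy--Schwarz inequality, and Step 2,
  \begin{equation*}
    \abs*{\int\phi'(y)\psi(x/\rho)\,\rd\mu}
    \lesssim\rho^{-1}D+\rho^{-1}D^{1/2}h^{1/2}+o(1)
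    \lesssim h^{1/2}+o(1).
  \end{equation*}
  Using \eqref{Eq_Concentration} and $\psi\lesssim\abs{x}^2$, in the limit we obtain
  \begin{equation*}
    h^{-1}\int\vartheta(y/h)V(y)\,\rd y\geq1/c-ch^{1/2}.
  \end{equation*}
  Since $V$ is continuous, letting $h\to0$ proves the assertion.
\end{proof}

\section{Proof of Theorem~\ref{Thm_TwoPoints}}

Suppose that the theorem fails for some $\Lambda$.
Then there is a sequence of counterexamples $g_i$, $(A_i,\mu_i,Q_i)$, $p_i$, $q_i$ with $\eta_i\to0$.
We pass to subsequences without further comment.
In particular, $\mu_i(B_1)$ converges to some $\Theta_*$.
By \eqref{Eq_Monotonicity} and the hypothesis, for either centre $z\in\set{p_i,q_i}$,
\begin{equation}
  \label{Eq_Pinched}
  \sup_{0<t\leq1/2}\abs*{t^{-1}\mu_i(B_t(z))-\Theta_*}
  +\int_{B_{1/2}(z)}R^{-1}Q_i(\del_R,\del_R)\,\rd\mu_i\longrightarrow0.
\end{equation}
Since $p_i\in\Sigma_i$, we have $\Theta_*\geq\epsilon_0$.
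Also by \eqref{Eq_Monotonicity}, $\mu_i(B_t(z))\lesssim t$ for all balls contained in $B_{1/2}$.

Introduce Fermi coordinates along the geodesic through $p_i$ and $q_i$, and rescale so that $p_i=(0,0)$ and $q_i=(1,0)$.
The distance between the two points tends to zero before rescaling, so the coordinate domains exhaust $\R^5$.
By \eqref{Eq_Pinched} and Proposition~\ref{Prop_Cones},
\begin{equation}
  \label{Eq_Line}
  \mu_i\to\tfrac12\Theta_*\,\sH^1|_{\set{r=0}}
  \qandq
  (Q_i)_{yy}\,\mu_i\to0.
\end{equation}
Let $d(z)$ be the Euclidean distance from $z$ to $\set{p_i,q_i}$, and let $S:=\set{0\leq y\leq1,\ r\leq1}$.

Steps 1--3 show that, for large $i$, the set $\sB_i\cap S$ is contained in the axis.
Suppose that this is not the case.

\setcounter{step}{0}
\begin{step}
  We choose a scale at which the tube is relatively widest.
\end{step}

The supremum of $r/d^{1/4}$ over $(\sB_i\cap S)\setminus\set{p_i,q_i}$ is positive.
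It is finite, because $r\leq d\leq2$ on $S$.
Choose a point $z_i$ in this set at which at least half of the supremum is attained.
By symmetry we can assume that $d(z_i)=\abs{z_i}$.
For the remainder of Steps 1--3, rescale by $\abs{z_i}$.
Then
\begin{equation*}
  \abs{z_i}=1,\qquad q_i=(L_i,0),\qquad L_i\to L\in[1/2,\infty],
\end{equation*}
and $S$ becomes $S_i:=\set{0\leq y\leq L_i,\ r\leq L_i}$.
With $\rho_i:=r(z_i)\in(0,1]$ we have
\begin{equation}
  \label{Eq_Tube}
  \sB_i\cap S_i\subset\set{r\leq2\rho_id^{1/4}}.
\end{equation}
For $y_0\in(0,L_i)$ set $d(y_0):=\min\set{y_0,L_i-y_0}$.
The cylinder $(y_0,0)+\frac14d(y_0)\,C$ lies in $S_i$, and $d\leq2d(y_0)$ on it.
Therefore, within this cylinder,
\begin{equation}
  \label{Eq_LocalTube}
  \sB_i\subset\set{r<3\rho_id(y_0)^{1/4}}.
\end{equation}

\begin{step}
  At the new scale we still have $\mu_i\to\frac12\Theta_*\,\sH^1|_{\set{r=0}}$.
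\end{step}

If $L<\infty$, then this is \eqref{Eq_Line}.
Let $L=\infty$.
By \eqref{Eq_Pinched} and Proposition~\ref{Prop_Cones}, $\mu_i\to\rd R\otimes\sigma$, where $\sigma$ has total mass $\Theta_*$ and satisfies \eqref{Eq_Balanced}.
Let $e:=(1,0)\in S^4$.
It suffices to prove that
\begin{equation}
  \label{Eq_Atom}
  \sigma(\set{e})\geq\Theta_*/2.
\end{equation}
Indeed, $\int(1+\inner{\omega}{e})\,\rd\sigma=\Theta_*$, so \eqref{Eq_Atom} forces $\sigma$ to consist of two atoms of mass $\Theta_*/2$ at $\pm e$.

To prove \eqref{Eq_Atom} we show that the energy per unit length of the tube is almost constant.
Let $Y$ be large.
By \eqref{Eq_LocalTube} and Proposition~\ref{Prop_Pointwise},
\begin{equation}
  \label{Eq_LongNeck}
  r^4\abs{\rF_{A_i}}^2\lesssim y^{1/4}/r+(r/y)^3
  \quad\text{for }Y\leq y\leq L_i/2\text{ and }y^{3/4}\leq r\leq y/4.
\end{equation}
Insert
\begin{equation*}
  v:=\bigl(\phi(y/Y)-\phi(4y/L_i)\bigr)\,\psi\,\del_y
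  \quad\text{with}\quad
  \psi:=\chi(r/y^{3/4})
\end{equation*}
into Definition~\ref{Def_Ideal}(b).
Here $\phi$ is smooth and non-decreasing, with $\phi=0$ on $(-\infty,1]$ and $\phi=1$ on $[2,\infty)$.
We have $\abs{\rd\psi}\lesssim y^{-3/4}$, and by \eqref{Eq_LongNeck} the support of $\rd\psi$ carries energy $O(y^{-1/2})$ per unit length.
Thus the terms involving $\rd\psi$ contribute $O(Y^{-1/4})$.
On the support of $v$, which has measure $O(L_i)$, the Christoffel symbols are $o(1/L_i)$.
Therefore,
\begin{equation*}
  \int\frac1Y\phi'(y/Y)\,\psi\,P^y_y\,\rd\mu_i
  =\int\frac4{L_i}\phi'(4y/L_i)\,\psi\,P^y_y\,\rd\mu_i+O(Y^{-1/4})+o(1).
\end{equation*}

The integral on the right is supported in $\set{L_i/4\leq y\leq L_i/2}$.
For small $\theta>0$, replacing $\psi$ by $\chi(r/\theta L_i)$ changes it by $O(L_i^{-1/2}+\theta^3)$, according to \eqref{Eq_LongNeck}.
After this replacement it converges to $\Theta_*/2$, by \eqref{Eq_Line}.
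Hence, so does the original integral.
On the left we have $P^y_y\leq1+o(1)$.
Letting $i\to\infty$ and using the homogeneity of the limit, we obtain
\begin{equation*}
  \int\phi'(y)\,\chi\bigl(Y^{1/4}r/y^{3/4}\bigr)\,\rd R\otimes\rd\sigma\geq\Theta_*/2-cY^{-1/4}.
\end{equation*}
As $Y\to\infty$, the left-hand side tends to $\sigma(\set{e})$.
This proves \eqref{Eq_Atom}.

\begin{step}
  We derive a contradiction.
\end{step}

By Step 2 and Definition~\ref{Def_Ideal}(c), a compact set disjoint from the axis is eventually disjoint from $\Sigma_i$, and $\rF_{A_i}\to0$ uniformly on it.
Since $z_i\in\sB_i\cap S_i$ and $d(z_i)=\abs{z_i}=1$, it follows that $\rho_i\to0$, $z_i\to(1,0)$, and $L\geq2$.

Let $\tilde\mu$ be a weak limit, on $(0,L)\times\R^4$, of the pushforwards of $\mu_i$ by $(y,x)\mapsto(y,x/\rho_i)$.
From now on $d(y):=\min\set{y,L-y}$.
For fixed $y_0\in(0,L)$ and large $i$, \eqref{Eq_LocalTube} remains valid with this definition.
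Hence, Proposition~\ref{Prop_Convexity} applies to each cylinder $(y_0,0)+\frac14d(y_0)\,C$, rescaled to $C$, with tube radius $3\rho_id(y_0)^{1/4}$ before rescaling.
Energy per unit length is invariant under rescaling.
Consequently, the pushforward of $\abs{x}^2\tilde\mu$ to $(0,L)$ is given by a convex function $V$ with
\begin{equation*}
  0\leq V(y)\lesssim d(y)^{1/2}.
\end{equation*}
Such a function vanishes identically.
Indeed, it tends to zero at $y=0$, and it either tends to zero at $y=L<\infty$ or grows sublinearly.
On the other hand, $d(1)=1$ and $r(z_i)=\rho_i$, so the last assertion of Proposition~\ref{Prop_Convexity} gives $V(1)>0$.
This is a contradiction.

\begin{step}
  For large $i$, every interior point of the segment from $p_i$ to $q_i$ is regular.
\end{step}

We return to the scale at which $q_i=(1,0)$.
We now know that $\sB_i\cap S$ lies in the axis.
Thus, for every $y_0\in(0,1)$, the ideal connection over the rescaled cylinder $(y_0,0)+\frac14d(y_0)\,C$ is $\rho$--thin for all $\rho>0$; here $d(y):=\min\set{y,1-y}$.
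By Proposition~\ref{Prop_Pointwise},
\begin{equation}
  \label{Eq_Final}
  \abs{\rF_{A_i}}^2\lesssim d(y)^{-3}r^{-1}
  \quad\text{for }0<r\leq d(y)/4.
\end{equation}
Near the open segment, $A_i$ by itself is therefore admissible and has density zero.
It is also stationary: \eqref{Eq_Stationary} holds for vector fields supported away from the axis, and multiplying $v$ by $1-\chi(r/t)$ produces an error which tends to zero with $t$.
By the $\epsilon$--regularity theorem, $A_i$ extends smoothly across the open segment.

Subtracting \eqref{Eq_Stationary} from Definition~\ref{Def_Ideal}(b), we find that $\int\inner{P}{\nabla v}\,\rd\nu_i=0$ for all $v$ supported near the open segment, where $\nu_i$ is supported on the axis.
Vector fields which agree with $\phi(y)x^j\del_j$ near the axis show that $\sum_jP^j_j=0$, that is, $P^y_y=1$, $\nu_i$--almost everywhere.
Vector fields which agree with $\phi(y)\del_y$ near the axis then show that $\nu_i=\theta_i\sH^1$ on the open segment, for a constant $\theta_i$.
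By \eqref{Eq_Final} and \eqref{Eq_Line}, $\abs{\rF_{A_i}}^2\to0$ in $L^1$ near the midpoint and $\theta_i\to\Theta_*/2>0$.
Hence, for large $i$, the open segment lies in $\Sigma_i$ and consists of regular points.

This contradicts the choice of the sequence, and Theorem~\ref{Thm_TwoPoints} follows.
\qed

\section{Proof of Proposition~\ref{Prop_Links}}
\label{Sec_Links}

The conclusions of Theorem~\ref{Thm_Limits} were proved for all ideal connections in dimension five.
It therefore suffices to show that the link of a tangent cone is an ideal connection over $S^5$.

Like every Uhlenbeck limit, the tangent cone defines an ideal connection $(A,\mu,Q)$ over $\R^6$.
By \eqref{Eq_Monotonicity}, $Q(\del_R,\cdot)=0$.
As in the proof of Proposition~\ref{Prop_Cones}, now with $\tr P=2$, it follows that $\mu=R\,\rd R\otimes\mu'$ for a measure $\mu'$ on $S^5$.
Hence, away from $0$, $\Sigma$ is the cone over a closed set $\Sigma'$.
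Since $\iota_{\del_R}\rF_A=0$, in radial gauge $A$ is the pullback of a Yang--Mills connection $A'$ over $S^5\setminus\Sigma'$.

Choose $\phi\in C_c^\infty(0,\infty)$ with $\phi\geq0$ and $\int\phi(R)R\,\rd R=1$.
For $\omega\in S^5$, define a bilinear form on $T_\omega S^5=\omega^\perp$ by
\begin{equation*}
  Q'_\omega:=\int_0^\infty Q_{R\omega}|_{\omega^\perp}\,\phi(R)R\,\rd R.
\end{equation*}
Then $0\leq Q'\leq g_{S^5}$, $\tr Q'=2$, and Definition~\ref{Def_Ideal}(a) holds.
Given a vector field $w$ on $S^5$, set $v(R\omega):=\phi(R)R\,w(\omega)$.
Since $P\del_R=\del_R$ and $\inner{\nabla_{\del_R}v}{\del_R}=0$, we have $\inner{P}{\nabla v}=\phi(R)\inner{P|_{\omega^\perp}}{\nabla^{S^5}w}$.
This gives (b).
Finally, $\mu(B_{r/2}(\omega))\leq c\,r\,\mu'(B_r(\omega))$ for $\omega\in S^5$ and small $r$.
Therefore, (c) for $(A,\mu,Q)$ implies (c) for $(A',\mu',Q')$, after decreasing $\epsilon_0$.
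\qed

\end{document}
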